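\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[The essential singularity of disordered pinning]{The essential singularity of pinning on a quenched renewal, a random walk or a defect line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the critical behavior of three disordered models when their quenched and annealed critical points differ: pinning on a quenched renewal, pinning on a random walk in dimension $d\ge3$, and pinning on an i.i.d.\ defect line. For pure power-law tails, the free energy at distance $u$ above the critical point is $\exp(-(K+o(1))u^{-1/2})$ for some $K\in(0,\infty)$. This is the Kosterlitz--Thouless singularity predicted by Derrida and Retaux. The exponent $1/2$ is not universal among regularly varying laws: a logarithmic factor in the tail, measured by a parameter $\kappa\ge0$, turns it into $2/(1+\sqrt{9+4\kappa})$. As a by-product, the random walk pinning model is diffusive at its critical point.
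\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}
Much of the rigorous theory of disordered pinning asks whether disorder moves the critical point. When it does, the annealed model no longer describes the transition, and one wants to know what replaces it. We answer this for three models. Throughout, $\kappa\ge0$ and $\gamma>0$ are fixed.

\subsubsection*{Pinning on a quenched renewal}
Alexander and Berger \cite{AB} take two recurrent renewals $\tau,\sigma$, freeze $\sigma$, and study
\[
\mathbf E_\tau\big[e^{\beta|\tau\cap\sigma\cap(0,\sigma_N]|}\,\mathbf 1_{\{\sigma_N\in\tau\}}\big].
\]
We assume that $\mathbf P(\tau_1=1)>0$ and that, for some $\alpha,\tilde\alpha>0$ with $\alpha+\tilde\alpha<1$,
\begin{equation}\label{ren}
\begin{split}
\mathbf P(\tau_1=n)&=c_\tau n^{-1-\alpha}\big(1+O(n^{-\gamma})\big),\\
\mathbf P(\sigma_1=n)&=c_\sigma n^{-1-\tilde\alpha}(\log n)^{-\kappa}\big(1+O((\log n)^{-\gamma})\big).
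\end{split}
\end{equation}
They prove that the critical points differ if $\alpha+\frac32\tilde\alpha<1$, and give examples of a shift for all $\alpha+\tilde\alpha<1$. Their result on the order of the transition concerns the unshifted regime $\alpha+\tilde\alpha\ge1$.

\subsubsection*{Pinning on a random walk}
Here $S,S'$ are independent discrete-time simple random walks on $\mathbb Z^d$, the walk $S'$ is frozen, and $S$ receives the weight $\exp(\beta\sum_{n=1}^N\mathbf 1_{\{S_n=S'_n\}})$. The critical points differ for every $d\ge3$ \cite{BT,BGdH,BS}. See \cite{BL25} for recent results in continuous time.

\subsubsection*{Pinning on a defect line}
Here a renewal $\tau$ receives the weight $\exp(\sum_{n=1}^N(h+\omega_n)\mathbf 1_{\{n\in\tau\}})$, with i.i.d.\ charges $\omega_n$. We assume that $\mathbf P(\tau_1=n)$ is positive and that, for some $\alpha>0$,
\begin{equation}\label{line}
\mathbf P(\tau_1=n)=c_\tau n^{-1-\alpha}(\log n)^{\kappa(1+\alpha)}\big(1+O((\log n)^{-\gamma})\big).
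\end{equation}
For Gaussian charges of any positive variance, for instance, the critical points differ if $\alpha>1/2$, and also if $\alpha=1/2$ and $\kappa=0$ \cite{AZ,BL18,DGLT}.

\subsection{On the order of the transition}
Tang and Chat\'e \cite{TC} predicted a transition of Kosterlitz--Thouless type for the defect line. Derrida and Retaux \cite{DR} arrived at the form $\exp(-K/\sqrt u)$ through a toy recursion on a tree. For that recursion the exponent $\frac12+o(1)$ is proved in \cite{CDDHLS}, and a continuous-time version is solved for special initial laws in \cite{HMP}. McCulloch and Nahum \cite{MN} conjecture that the random walk pinning model in $d=3$ has a transition of infinite order, at which the polymer is Brownian.

For the pinning models themselves, the best bound that we know of in the shifted regime is the smoothing inequality: the free energy is $O(u^2)$. It is due to Giacomin and Toninelli \cite{GT} for the defect line, and to Berger and Lacoin \cite{BL11} for continuous-time walks. For directed polymers in a bulk environment, Lacoin \cite{La} has shown that the transition is of infinite order.

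\subsection{A common framework}
Let $(\xi_n)_{n\in\mathbb Z}$ and $(\omega_n)_{n\in\mathbb Z}$ be independent i.i.d.\ sequences, with $\E|\omega_1|+\E e^{\omega_1}<\infty$, and put $\zeta_n=e^{h+\omega_n}$. Intervals $J=(a,b]$ are intervals of integers. A \emph{function of $J$} is a translation covariant function of $(\xi_n)_{n\in J}$. Given a positive function $U(J)=U(a,b)$, set $Z_{a,a}=1$ and
\[
Z_{a,b}=\sum_{m\ge1}\ \sum_{a=n_0<\dots<n_m=b}\ \prod_{i=1}^mU(n_{i-1},n_i)\,\zeta_{n_i}.
\]
Fix $\rho>1$, and let
\[
\theta=\frac1\rho,\qquad \Phi(n)=\Big(\frac{(\log(e+n))^\kappa}{1+n}\Big)^{\rho}.
\]
Our hypotheses say that a jump of length $n$ has weight of order $\Phi(n)$, and that this weight hardly depends on the environment near its ends.

\smallskip\noindent
(H1) There is a function $\bar U(J)$, defined also for empty $J$, such that $U(J')\le\bar U(J)$ whenever $J\subset J'$, and $\E\bar U(J)\le C\Phi(|J|)$.

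\smallskip\noindent
(H2) There is a function $\|J\|\ge|J|$, the \emph{size} of $J$, such that $\PP(\|J\|>x)\le C|J|/x$ for $x>0$, and $\|J\cup J'\|\le C(\|J\|+\|J'\|)$ for adjacent intervals.

\smallskip\noindent
(H3) For $0<\eta\le1$ there are non-negative functions $U_\eta^\pm\le\bar U$ such that
\[
U_\eta^-(J)\le U(J_1\cup J\cup J_2)\le U_\eta^+(J)
\]
whenever $J_1,J,J_2$ are consecutive and $\|J_1\|,\|J_2\|\le\eta|J|$. For some $c_*,c>0$ and all $n=|J|\ge1$,
\[
\E\Big[\Big(\frac{U^\pm_\eta(J)}{\Phi(n)}\Big)^\theta\Big]=c_*+O\big(\eta^c+(\log(e+n))^{-c}\big),\qquad
\E\Big[\Big(\log_-\frac{U_1^-(J)}{\Phi(n)}\Big)^2\Big]\le C.
\]

By Kingman's theorem the free energy $\F(h)=\lim N^{-1}\log Z_{0,N}$ exists almost surely and in $L^1$. It is non-negative by (H3), and it is convex and non-decreasing. The quenched and annealed critical points are
\[
h_c=\sup\{h:\F(h)=0\},\qquad h_c^{\rm ann}=-\log\Big(\E e^{\omega_1}\sum_{n\ge1}\E U(0,n)\Big).
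\]
Both are finite, and $\E Z_{0,N}$ grows exponentially when $h>h_c^{\rm ann}$.

\begin{proposition}\label{models}
The three models are of this form and satisfy \textup{(H1)--(H3)}. For the quenched renewal, $\rho=(1-\alpha)/\tilde\alpha$. For the random walk in $d\ge3$, $\rho=d/2$ and $\kappa=0$. In both cases $\omega\equiv0$ and $e^h=e^\beta-1$. For the defect line, $\rho=1+\alpha$.
\end{proposition}

This is checked in Appendix~\ref{app}.

\section{Main results}

\subsection{Results and comments}
Set
\[
\lambda=\frac{1+\sqrt{9+4\kappa}}2 .
\]

\begin{theorem}\label{main}
Assume \textup{(H1)--(H3)} and $h_c>h_c^{\rm ann}$. There is $K\in(0,\infty)$ such that
\[
\lim_{u\downarrow0}\ u^{1/\lambda}\log\F(h_c+u)=-K .
\]
In particular, if $\kappa=0$, then $\F(h_c+u)=\exp\big(-(K+o(1))/\sqrt u\big)$.
\end{theorem}

Using $\beta$ in place of $h$ only changes $K$. The proof also describes the critical point. For an interval $I$, let
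\begin{equation}\label{W}
W_I=\sum_{a,b\in I,\ a\le b}\zeta_aZ_{a,b},\qquad W_L=W_{(0,L]} .
\end{equation}
This is the total weight of the non-empty sets of contacts in $I$.

\begin{theorem}\label{crit}
Under the same assumptions, at $h=h_c$:

(i) $\E[(\sum_{n\ge0}Z_{0,n})^s]$ is finite for $0<s<\theta$ and infinite for $s>\theta$;

(ii) $\E[W_L^\theta]\sim c_*^{-1}L\,(\log L)^{-1-\kappa}$ as $L\to\infty$.
\end{theorem}

\textbf{1.} The theorems apply to the random walk pinning model in every dimension $d\ge3$. They apply to the quenched renewal \eqref{ren} whenever $\alpha+\frac32\tilde\alpha<1$, and to the Gaussian defect line \eqref{line} in the cases listed above.

\textbf{2.} For $\kappa=0$ the exponent depends neither on $\rho$ nor on the disorder. But a slowly varying factor, which leaves the annealed exponent unchanged, does change the quenched one. Every value in $(0,\frac12]$ occurs.

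\textbf{3.} For the random walk, $\sum_nZ_{0,n}=\mathbf E_S[\exp(\beta\sum_{n\ge1}\mathbf 1_{\{S_n=S'_n\}})]$. At $\beta_c$ this is finite for almost every $S'$. So the polymer measures with free endpoint converge in total variation to a law equivalent to that of $S$. Under this law there are finitely many collisions and Donsker's theorem holds. With Theorem~\ref{main}, this confirms both parts of the prediction of \cite{MN} for this model.

\textbf{4.} We do not compute $K$. We do not treat $\kappa<0$, general slowly varying factors, or the case $h_c=h_c^{\rm ann}$.

\textbf{5.} Several ingredients come from earlier work. Rare stretches are used as in \cite{GT,AB}, and the fractional moment criterion in Proposition~\ref{dilute} is that of \cite{DGLT}. Studying the tail exponent of the partition function at criticality follows the approach of Junk and Lacoin \cite{JL,La} to directed polymers. For $\kappa=0$, our limiting equation and its exponential solutions appear in \cite{DR}, and the Laplace transform of the equation is studied in \cite{CDDS}. It is also Simon's $A$-equation \cite{Si}, and the substitution in Section~\ref{linsec} is a form of the classical linearization of Riccati equations. The functional $D$ in Lemma~\ref{apriori} is adapted from \cite{CDHLS}.

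\subsection{Organization of the rest of the paper}
We follow the moments of $W_L$ of order close to $\theta$, as functions of $t=\log L$. Section~\ref{rare} gives a finite-volume criterion for localization. Section~\ref{trials} shows that the normalized moment of order $\theta$ tends to zero at $h_c$; this is the only place where $h_c>h_c^{\rm ann}$ enters. Section~\ref{coarse} shows that small moments obey a Riccati equation, and Section~\ref{limits} reduces it to a planar system with a saddle of unstable exponent $\lambda$. In Section~\ref{end}, convexity in $h$ shows that the amplitude of the unstable mode is asymptotically proportional to $u$. The saddle is therefore left at a time of order $u^{-1/\lambda}$, and $-\log\F$ is the time at which the solution then explodes.

\subsection{Notations}
The positive constants $c,C$ may change from line to line. We often use $(\sum x_i)^s\le\sum x_i^s$ for $s\le1$, and $\Phi(ML)\ge M^{-\rho}\Phi(L)$ for $M\ge1$. The forward and backward filtrations are
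\[
\mathcal G_b=\sigma(\omega_n,\xi_n:n\le b),\qquad \mathcal G'_a=\sigma(\omega_n,\xi_{n+1}:n\ge a).
\]
The variable $\zeta_aZ_{a,b}$ is measurable for both.

Put $Y_L=\Phi(L)W_L$ and $X_L=\theta\log Y_L$. For $L=\lfloor e^t\rfloor$, define
\[
g_t(dx)=c_*e^x\,\PP(X_L\in dx),\qquad
G_t(p)=\int e^{-px}g_t(dx)=c_*\E\big[Y_L^{\theta(1-p)}\big].
\]
A superscript $h$ is added when needed. The negative half-line carries little mass:
\begin{equation}\label{neg}
\int_{x\le-y}e^{-px}g_t(dx)\le c_*e^{-y/2}\qquad(y\ge0,\ p\le\tfrac12).
\end{equation}
Taking $y=\eps^{-1/2}$ with $\eps$ small gives
\begin{equation}\label{monop}
G_t(p)\le2G_t(p_0)+\eps^2\qquad(-\eps\le p_0\le p\le\eps).
\end{equation}

\section{Rare-stretch strategy: a finite-volume criterion}\label{rare}

\subsection{Regular endpoints}
Let $V_b\ge0$ be finitely many variables, not necessarily adapted to a filtration $(\mathcal H_b)$. The concave inequality of \cite{Bu} states that
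\begin{equation}\label{conc}
\E\Big[\Big(\sum_bV_b\Big)^s\Big]\le2\,\E\Big[\Big(\sum_b\E[V_b|\mathcal H_b]\Big)^s\Big],\qquad0<s\le1 .
\end{equation}
Indeed, call the two sums $S$ and $\hat S$. Stopping just before the partial sums of $\hat S$ exceed $y$ gives $\E[S\wedge y]\le2\E[\hat S\wedge y]$, and $x^s$ is a mixture of the functions $x\wedge y$.

For a block $I=(k,k']$, let $W_I^R$ be the part of \eqref{W} in which $\|(k,a]\|$ and $\|(b,k']\|$ are at most $R|I|$. We call such endpoints \emph{$R$-regular}, and define $Y^R_L,X^R_L$ accordingly. Applying \eqref{conc} to each of our two filtrations and using (H2), we get
\begin{equation}\label{reg}
\E[(W_L-W_L^R)^s]\le CR^{-s}\,\E[W_L^s].
\end{equation}
If two blocks of length $L$ are separated by an interval $J$ with $\eta|J|\ge RL$, every jump between $R$-regular endpoints has weight between $U^-_\eta(J)$ and $U^+_\eta(J)$.

\subsection{Localization strategy}
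Let
\[
\Gamma^R(L,\ell)=\ell\int_\ell^{2\ell}e^x\,\PP(X_L^R\ge x)\,dx .
\]

\begin{proposition}\label{criterion}
There are $R_0,K_0$, and numbers $\ell_1(R)$ for $R\ge R_0$, all independent of $h$ and $L$, such that
\[
\ell\ge\ell_1(R)\ \text{ and }\ \Gamma^R(L,\ell)\ge K_0\quad\Longrightarrow\quad\F(h)\ge e^{-13\ell}/L .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We show that for a constant $C_1$ independent of $R$,
\begin{equation}\label{one}
e^x\ge C_1R\ \text{ and }\ \pi:=\PP(X_L^R\ge x)\ge C_1e^{-x}\quad\Longrightarrow\quad\F\ge e^{-x}/L .
\end{equation}
Call a block of length $L$ good if its $X^R$ is at least $x$. Repeatedly skip $\lceil R\rceil$ blocks and visit the next good block. The resulting cycles are i.i.d. The gap $J$ of a cycle consists of $j$ blocks, with $\E j\le R+1/\pi\le2e^x/C_1$. The logarithm of the weight of the cycle is at least
\[
\rho x-\rho\log j-\log_-\big(U_1^-(J)/\Phi(|J|)\big).
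\]
By Cauchy--Schwarz and (H3), the last term has mean at most $C\sum_{i\ge0}\pi(1-\pi)^{i/2}\le2C$. So for large $C_1$ the mean gain per cycle is at least $1$, and the mean length is at most $Le^x$. End the path with one more jump, and \eqref{one} follows from the law of large numbers.

\textbf{Step 2.} Suppose that $\Gamma^R(L,\ell)\ge K_0$, that $\ell$ is large in terms of $R$, and that \eqref{one} applies to no $x\in[\ell,2\ell]$. Then
\begin{equation}\label{K0}
K_0\le C_1\ell^2 .
\end{equation}
Form a group of $M_1=\lfloor e^{\ell/2}\rfloor$ blocks, and let $X_{(i)}$ be the value of $X^R$ in block $i$. Take $i<i'$ separated by a gap $J$ of $j\ge R$ blocks. Consider the event that $X_{(i)},X_{(i')}\ge\ell$ and that:
\begin{itemize}
\item no other block has $X^R\ge\ell$;
\item $U_1^-(J)\ge c\,\Phi(|J|)$;
\item the parts of the group before block $i$ and after block $i'$ have size at most $CM_1L$.
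\end{itemize}
For suitable $c,C$, these three conditions together have probability at least $\frac12$. They are independent of blocks $i$ and $i'$. By (H2), the third one makes the outer $R$-regular endpoints $R_0$-regular for the group, for a fixed $R_0$. So on this event
\[
X^{R_0}_{M_1L}\ge X':=X_{(i)}\wedge2\ell+X_{(i')}\wedge2\ell-\log j-\log M_1-C\ \in[0.9\ell,4\ell].
\]
The events are disjoint; put $X'=-\infty$ outside them. Since $\E[e^{X_{(i)}\wedge2\ell};X_{(i)}\ge\ell]\ge K_0/\ell$, summing over $i,i'$ gives $\E e^{X'}\ge cK_0^2/\ell$. Hence for some $y\in[0.9\ell,4\ell]$,
\[
\E\big[e^{X'};\,y\le X'\le y+\ell/8\big]\ge cK_0^2/\ell .
\]

If \eqref{one} applies to $(R_0,M_1L,y)$, then $\F\ge e^{-5\ell}/L$. Otherwise take $M_2=\lfloor e^{y-0.7\ell}\rfloor$ groups, so that $M_2\PP(X'\ge y)\le C_1e^{-0.7\ell}$. Ask that exactly one group has $X'\in[y,y+\ell/8]$, and that the intervals on both sides of it have size at most $CL'$, where $L'=M_1M_2L\le e^{4\ell}L$. On this event,
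\[
X^{R_0}_{L'}\ge X'-\log M_2\in[0.7\ell,\ell],
\]
and the exponential of the right side has integral at least $cK_0^2/\ell$ over the event. Therefore $\Gamma^{R_0}(L',\ell/2)\ge cK_0^2$, with $c$ independent of $R$ and $K_0$.

\textbf{Step 3.} Let $\ell_1(R)$ be the lower bound on $\ell$ used in Step 2. It does not depend on $K_0$. Choose $K_0$ with $cK_0\ge1$ and $K_0\ge4C_1\ell_1(R_0)^2$. By \eqref{K0} we have $\ell/2\ge\ell_1(R_0)$, so Step 2 can be repeated with $(R_0,L',\ell/2)$. Again by \eqref{K0}, the repetition must end with an application of \eqref{one}. By then the length has been multiplied by at most $e^{8\ell}$.
\end{proof}

\begin{corollary}\label{tail}
There is $K_1$ such that for all $\eta>0$ and $\ell\ge\ell_0(\eta)$:

(i) if $\F(h)=0$, then $g_t([\ell,\infty))\le K_1/\ell+\eta\,G_t(0)$;

(ii) if $\F(h)<e^{-t-13\ell}$ and $0\le p\le\frac12$, then $g_t([\ell,2\ell])\le K_1/\ell+\eta\,e^{2p\ell}G_t(p)$.
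\end{corollary}

\begin{proof}
For large $R$, \eqref{reg} bounds the contribution of $\{W^R_L<W_L/2\}$ by the terms containing $\eta$. On the complement, $X_L-1\le X^R_L\le X_L$. So the complement contributes to $g_t([\ell,2\ell])$ at most
\[
C\big(\Gamma^R(L,\ell/2)+\Gamma^R(L,\ell)\big)/\ell\le2CK_0/\ell .
\]
This gives (ii). Summing this bound over dyadic intervals gives (i).
\end{proof}

\section{Repeated trials: proof of the first part of Theorem \ref{crit}}\label{trials}

\subsection{Many large values produce a larger one}
Say that $\nu>0$ is \emph{attained} at $h$ if $\PP(Z_{0,m}>y)>y^{-\nu}$ for some $m\ge1$ and $y>1$. This is an open condition on $h$. Let $\nu_*\in[0,\infty]$ be the infimum of the attained values. Then
\begin{equation}\label{sup}
\PP\big(\sup_nZ_{0,n}>y\big)\le y^{-\nu_*}\qquad(y>1).
\end{equation}
Indeed, suppose that $\pi=\PP(\max_{n\le m}Z_{0,n}>y)>y^{-\nu}$. Restarting at successive stopping times, we find $n\le km$ with $\PP(Z_{0,n}>y^k)\ge\pi^k/(km)$. For large $k$ this shows that $\nu$ is attained.

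\begin{lemma}\label{amp}
Let $\nu$ be attained. Let $M_b\ge0$ be adapted to $(\mathcal G_b)$, with $M_{b'}\ge M_bZ_{b,b'}$ for $b\le b'$. Let $M^{(j)}$ be the $j$-th largest value of $M$ on an interval $I$. Let $M^*$ be its maximum on $I$ extended to the right by $C\log|I|$. Then for $0<s\le1$,
\begin{equation}\label{amp1}
\E[(M^{(j)})^s]\le Cj^{-s/\nu}\,\E[(M^*)^s].
\end{equation}
If moreover $q>\nu$ and $s\le q$, then
\begin{equation}\label{amp2}
\E\Big[\Big(\sum_{b\in I}M_b^q\Big)^{s/q}\Big]\le C\,\E[(M^*)^s].
\end{equation}
The constants are locally uniform in $h$ and $s$.
\end{lemma}

\begin{proof}
Choose $m,y,\pi$ with $y^{-\nu}<\pi<\PP(Z_{0,m}>y)$. We may assume that $j$ is large. Let $k$ be the largest integer with $km\le j\pi^k$. Then $km\le C\log j$ and $y^k\ge cj^{1/\nu}$.

Fix $x>0$. Let $b_1<b_2<\cdots$ be the successive times in $I$ at which $M_b>x$, with a wait of at least $km$ after each one. If $M^{(j)}>x$, there are at least $n=\lceil j/(km)\rceil\ge\pi^{-k}$ of them. Call trial $i$ a success if $Z_{b_i,b_i+km}>y^k$. Given the past, this has probability at least $\pi^k$. Let $\mathcal S$ be the event that some trial succeeds. Summing over the first success,
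\[
\PP(\mathcal S)\ge n\pi^k\,\PP(\{M^{(j)}>x\}\setminus\mathcal S)\ge\PP(M^{(j)}>x)-\PP(\mathcal S).
\]
Thus $\PP(M^{(j)}>x)\le2\PP(M^*>xy^k)$, which gives \eqref{amp1}. For \eqref{amp2}, use $\sum_bM_b^q\le\sum_i2^i(M^{(2^i)})^q$.
\end{proof}

\subsection{The tail exponent at the critical point}

\begin{proposition}\label{dilute}
At $h=h_c$ we have $\nu_*=\theta$, Theorem~\ref{crit}(i) holds, and $G_t(0)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Since $\F(h_c)=0$, Corollary~\ref{tail}(i) with $\eta=\frac12$ shows that $G_t(0)$ is bounded. With small $\eta$, it then shows that $(Y_L^\theta)_L$ is uniformly integrable. If some $\nu<\theta$ were attained, $\E Z_{0,km}^\theta$ would grow exponentially in $k$, and $G_t(0)$ would be unbounded. So $\nu_*\ge\theta$. If $\nu_*>1$, then $\E Z_{0,n}$ would be bounded by \eqref{sup}, contrary to $h_c>h_c^{\rm ann}$. So $\nu_*\le1$.

Suppose that $\nu_*>\theta$. Take $s<\nu_*<\nu$, both close to $\nu_*$, and put $z_n=\E Z_{0,n}^s$. By \eqref{sup} and \eqref{amp1} with $M_b=Z_{0,b}$, we have $\sum_{n<L}z_n\le CL^{1-s/\nu}$. By (H1), $\E U(0,n)^s\le Cn^{-1-c_1}$, with $c_1\in(0,1)$ uniform for $s$ near $\nu_*$. Let
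\[
\psi_k=\sum_{0\le a<k\le b}z_a\,\E[(U(a,b)\zeta_b)^s].
\]
The average of $\psi_k$ over $k\le L$ is at most $CL^{1-s/\nu-c_1}$. This tends to $0$ if $s$ and $\nu$ are close enough. So $\psi_k<1$ for some $k$, and this remains true for some $h>h_c$. Decomposing on the jump that first reaches $[k,\infty)$ gives $z_n\le\psi_k\max_{n'<n}z_{n'}$ for $n\ge k$. Then $z_n$ is bounded and $\F(h)=0$, a contradiction.

So $\nu_*=\theta<1$. For $s<\theta$, Theorem~\ref{crit}(i) follows from \eqref{sup} and \eqref{amp2} with $q=1$. For $s>\theta$ it follows because $s$ is attained.

Finally, let $k=\lceil R\rceil$ and $I=(kL,(k+1)L]$. Then
\[
U_1^-((0,kL])\,W_I^R\le\sum_{n\in I}Z_{0,n}\longrightarrow0\quad\text{a.s.}
\]
By (H3), $Y_L^R\to0$ in probability for each $R$. Now \eqref{reg} and uniform integrability give $G_t(0)\to0$.
\end{proof}

Fix $\theta<\nu<q<\min(1,2\theta)$. Fix $u_0>0$ such that $\nu$ is attained at $h_c-u_0$. \emph{From now on $|h-h_c|\le u_0$, and constants are uniform in this range.}

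\subsection{Jumps between adjacent blocks}
Given $L$, let $\Xi(J)=1+(\bar U(J)/\Phi(L))^{1/2}$ and
\[
\bar W_{(k,k']}=\sum_{k<a\le b\le k'}\Xi((k,a])\,\zeta_aZ_{a,b}\,\Xi((b,k']).
\]
By (H1),
\begin{equation}\label{adj}
U(b,a)\le\Phi(L)\,\Xi((b,k])\,\Xi((k,a])\qquad(b\le k<a).
\end{equation}

\begin{lemma}\label{bdry}
Let $L$ be large, $L^{-1/3}\le\eta\le\frac12$ and $\theta/2\le s\le q$. There is $L'\in[(1-\eta)L,L]$ such that $\E[\bar W_{(0,L']}^s]\le C\eta^{-2}\,\E[W_L^s]$.
\end{lemma}

\begin{proof}
Let $I=(\sqrt L,L-\sqrt L]$, and set
\[
A_a=\frac1L\sum_{0\le k<a}\Xi((k,a])^q,\qquad B_b=\frac1L\sum_{b\le k'\le L}\Xi((b,k'])^q .
\]
Their means are bounded, since $\rho q<2$. Also $B_b$ is independent of $\mathcal G_b$, and $A_a$ of $\mathcal G'_a$. By Jensen's inequality and two applications of \eqref{conc},
\begin{align*}
\frac1{L^2}\sum_{k<k'\text{ in }I}\E\bar W_{(k,k']}^s
&\le\E\Big(\sum_{a\le b\text{ in }I}A_a(\zeta_aZ_{a,b})^qB_b\Big)^{s/q}\\
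&\le C\,\E\Big(\sum_{a\le b\text{ in }I}(\zeta_aZ_{a,b})^q\Big)^{s/q}.
\end{align*}
Apply \eqref{amp2} to $M_b=(\sum_{a\in I,a\le b}(\zeta_aZ_{a,b})^q)^{1/q}$. The last expectation is then at most $C\,\E(\sum_{a\in I}(M'_a)^q)^{s/q}$, where $M'_a=\max_{a\le b\le L}\zeta_aZ_{a,b}$.

For $a'<a$ we have $M'_{a'}\ge(\zeta_{a'}Z_{a',a}/\zeta_a)M'_a$. The factor in parentheses is independent of $\mathcal G'_a$ and has the law of $Z_{a',a}$. So \eqref{amp2} applies in reversed time, and gives the bound $C\,\E W_L^s$. There are at least $c\eta^2L^2$ pairs with $k'-k\ge(1-\eta)L$, and the lemma follows by stationarity.
\end{proof}

\section{Coarse-graining: a Riccati equation for the moments}\label{coarse}

\subsection{One step}
Write $\Psi_t(p)=(p+\kappa/t)G_t(p)+G_t(p)^2$. The linear term will come from paths that visit one block, and the quadratic term from paths that visit two.

\begin{lemma}\label{step}
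Let $1/t\le\eps\le\eps_0$, with $\eps_0$ small, and put $\Delta_0=\eps^{-9/10}$. Let $p\in\mathbb C$ have $|p|\le\eps$ and real part $p'$. Assume that $G_t(p')\le\eps$, and set $v_{t,\Delta}=\int_{x\le3\Delta}e^{-p'x}g_t(dx)$. Then for $\Delta_0\le\Delta\le16\Delta_0$,
\begin{align}
G_{t+\Delta}(p')&\le G_t(p')+\Delta\Psi_t(p')+C\Delta\eps^{2+c},\label{up}\\
G_{t+\Delta}(p)&=G_t(p)+\Delta\Psi_t(p)-V_{t,\Delta}+O\big(\Delta\eps\,v_{t,\Delta}+\Delta\eps^{2+c}\big),\label{two}
\end{align}
where $V_{t,\Delta}$ does not depend on $p$, and $|V_{t,\Delta}|\le C(v_{t,\Delta}+\eps^2)$. If also $\Delta\le4\Delta_0$, then
\begin{equation}\label{flux}
v_{t,\Delta}\le G_t(p')-G_{t+4\Delta}(p')+C\Delta\eps^2 .
\end{equation}
Finally, $G_{t+\Delta}(p')\le C\eps$ for $0\le\Delta\le\Delta_0$, and
\begin{equation}\label{Fup}
\F(h)\le Ce^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L=\lfloor e^t\rfloor$, $N=\lfloor e^{t+\Delta}\rfloor$, $M=\lfloor e^\Delta\rfloor$, $\chi=\Phi(N)/\Phi(L)$, $R=1/\eps$ and $s=\theta(1-p)$. Then
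\begin{equation}\label{chi}
M\chi^s=1+\Delta(p+\kappa/t)+O(\Delta^2\eps^2).
\end{equation}
Let $J$ be a gap of $j\le3e^\Delta$ blocks, each of length $L(1+O(\eps^{1/5}))$. By (H1), (H3) and the bound $|y^s-y^\theta|\le C\eps(1+y)$,
\begin{equation}\label{gap}
\E\Big|\Big(\frac{\bar U(J)}{\Phi(L)}\Big)^s\Big|\le\frac Cj,\qquad
\E\Big(\frac{U_\eps^\pm(J)}{\Phi(L)}\Big)^s=\frac{c_*+O(\eps^c)}j .
\end{equation}
Let $W_{(1)},\dots,W_{(M)}$ be the weights of the first $M$ blocks of length $L$.

\textbf{Step 1: upper bound.} In this step $p$ is real. We claim that
\begin{equation}\label{Sigma}
G_{t+\Delta}(p)\le\Sigma+\Delta G_t(p)^2+C\Delta\eps^{2+c},\qquad
\Sigma=c_*\E\Big(\Phi(N)\sum_{i\le M}W_{(i)}\Big)^s .
\end{equation}
Take $L'$ from Lemma~\ref{bdry} with $\eta=\eps^{1/5}$. Cover $(0,N]$ by $M'=\lceil N/L'\rceil\le(1+C\eta)M$ blocks of length $L'$, and sort the paths by the set of blocks they visit. By stochastic domination, the paths that visit one block contribute together at most $\Sigma+C\eta\eps$.

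Split any other set of blocks into maximal runs of consecutive blocks. Bound jumps inside a run by \eqref{adj}, and a jump across a gap $J$ by $\bar U(J)$. The resulting factors are independent. So the contribution of the set to $\E(\Phi(L)W_N)^s$ is at most a product of
\begin{itemize}
\item $C\eps$ for each run of one block,
\item $(C\eps^{3/5})^n$ for each run of $n\ge2$ blocks,
\item $C/j$ for each gap of $j$ blocks.
\end{itemize}
The sum over the length of a gap gives $C\Delta$. The position of the first block and the normalization give $M'\chi^s\le C$. Apart from pairs of non-adjacent blocks, these sets therefore contribute $O(\eps^{6/5}+\Delta^2\eps^3)=O(\Delta\eps^{2+1/10})$.

Pairs with a gap of $j<R^2$ blocks contribute $O(\eps^2\log R)$. For $j\ge R^2$, bound the jump by $U_\eps^+(J)$ when both blocks have $R$-regular endpoints, and by $\bar U(J)$ otherwise. By \eqref{reg} and \eqref{gap}, these pairs contribute at most $\Delta G_t(p)^2+C\Delta\eps^{2+c}$. This proves \eqref{Sigma}.

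Since $\Sigma\le M\chi^sG_t(p)$, we get \eqref{up}. For $\Delta\le\Delta_0$, the same expansion with $M'\le3e^\Delta$ gives $G_{t+\Delta}(p)\le C\eps$. For an arbitrary number $n$ of blocks, each gap factor is at most $C$, so each set contributes at most $1$. Thus $\E(\Phi(L)W_{nL'})^s\le2^n$, which gives \eqref{Fup}.

For \eqref{flux}, use \eqref{Sigma} with $4\Delta$ in place of $\Delta$. The blocks with $X>3\Delta$ contribute to $\Sigma$ at most $(1+C\Delta\eps)(G_t(p)-v_{t,\Delta})$. By Jensen's inequality, the others contribute at most
\[
C\big(e^{-4(\rho-1)\Delta}\,\E[Y_L;X_L\le3\Delta]\big)^s\le Ce^{-(\rho-1)s\Delta}.
\]

\textbf{Step 2: an explicit minorant.} Now $p$ is complex. Call a block of length $L$ \emph{active} if its $X$ exceeds $3\Delta$. This has probability $\pi\le Ce^{-3\Delta}$. Define $\tilde W\le W_N$ as follows.
\begin{itemize}
\item If none of the $M$ blocks is active, $\tilde W=\sum_iW_{(i)}$.
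\item If only block $i$ is active, $\tilde W=W_{(i)}$.
\item If only $i<i'$ are active, and their gap $J$ has at least $R^2$ blocks, $\tilde W=W^R_{(i)}U^-_\eps(J)W^R_{(i')}$.
\end{itemize}
In all other cases $\tilde W=0$. We compute $\tilde G(p)=c_*\E(\Phi(N)\tilde W)^s$. Write $\mathcal E=\Delta\eps\,v_{t,\Delta}+\Delta\eps^{2+c}$ and $v(p)=\int_{x\le3\Delta}e^{-px}g_t(dx)$.

Let $\tilde v(p)$ be the contribution of the first case. By subadditivity, $\tilde v(p')\le2v_{t,\Delta}$. Both $v(p)$ and $\tilde v(p)$ are integrals of $e^{-px}$ over $x\le C\Delta$, and the range $x\le-\Delta$ contributes $O(e^{-\Delta/2})$, as in \eqref{neg}. Hence
\[
v(p)-\tilde v(p)=V_{t,\Delta}+O(\mathcal E),\qquad V_{t,\Delta}:=v(0)-\tilde v(0),
\]
and $V_{t,\Delta}$ satisfies the stated bound.

The second case contributes $M\chi^s(1-\pi)^{M-1}(G_t(p)-v(p))$.

In the third case, drop the condition that the other blocks are inactive. By H\"older's inequality and (H1), this changes each gap factor by $O(j^{-1}(M\pi)^{c})$. By \eqref{reg},
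\[
c_*\E[(Y_L^R)^s;X_L>3\Delta]=G_t(p)+O(v_{t,\Delta}+\eps^{1+c}).
\]
Also $\sum_{R^2\le j<M}(M-j-1)/j=M\Delta(1+O(\eps^c))$. So by \eqref{chi} and \eqref{gap} this case contributes $\Delta G_t(p)^2+O(\mathcal E)$. Altogether,
\[
\tilde G(p)=G_t(p)+\Delta\Psi_t(p)-V_{t,\Delta}+O(\mathcal E).
\]

\textbf{Step 3: comparison.} At the real point $p'$, subadditivity on the event that some block is active gives
\[
\Sigma\le\tilde v(p')+M\chi^{\operatorname{Re}s}\big(G_t(p')-v(p')\big)+CM\pi .
\]
With \eqref{Sigma}, this yields $G_{t+\Delta}(p')\le\tilde G(p')+O(\mathcal E)$. For $y\ge\tilde y\ge0$ we have $|y^s-\tilde y^s|\le2(y^{\operatorname{Re}s}-\tilde y^{\operatorname{Re}s})$. Since $W_N\ge\tilde W$, it follows that $G_{t+\Delta}(p)=\tilde G(p)+O(\mathcal E)$. This is \eqref{two}.
\end{proof}

\subsection{Many steps}
Iterating \eqref{up} with $2\eps$ in place of $\eps$ gives a local bound. For real $|p|\le\eps$ and $1/t\le\eps\le\eps_0/2$,
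\begin{equation}\label{local}
G_t(p)\le\eps\quad\Longrightarrow\quad G_{t'}(p)\le C\eps\ \text{ for all }t'\in[t,t+c/\eps].
\end{equation}
Let $\mathcal R_{t,t'}(p)=G_{t'}(p)-G_t(p)-\int_t^{t'}\Psi_r(p)\,dr$.

\begin{proposition}\label{ricc}
Let $\eps\le\eps_0$, and let $\mathcal T\subset[1/\eps,\infty)$ be a compact interval of length at least $1/\eps$. For $i=1,2$, suppose that $|p_i|\le\eps$ and that $G_t(\operatorname{Re}p_i)\le\eps$ on $\mathcal T$. Then for $t\le t'$ in $\mathcal T$,
\[
|\mathcal R_{t,t'}(p_1)-\mathcal R_{t,t'}(p_2)|\le C|\mathcal T|\eps^{2+c}.
\]
If $p_1$ is real and $t'-t\ge\Delta_0$, then also $\mathcal R_{t,t'}(p_1)\le C|\mathcal T|\eps^{2+c}$.
\end{proposition}

\begin{proof}
Suppose that $t'-t\ge\Delta_0$, and cut $[t,t']$ at equally spaced points $t_k$, with step $\Delta\in[\Delta_0,2\Delta_0]$. The right side of \eqref{flux} telescopes, so $\sum_kv_{t_k,2\Delta}\le C|\mathcal T|\eps^2$. Apply \eqref{two} from time $t_{k-1}$, with steps between $\Delta$ and $2\Delta$. It shows that the oscillation of $G$ on $[t_k,t_{k+1}]$ is at most $C(v_{t_{k-1},2\Delta}+\Delta\eps^2)$. On the first interval it is at most $2\eps$. So $\int\Psi$ differs from its Riemann sum by $O(|\mathcal T|\Delta\eps^3)$. Summing \eqref{two} and \eqref{up} gives the two claims.

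If $t'-t<\Delta_0$, use the additivity of $\mathcal R$ and an endpoint of $\mathcal T$ far from both times.
\end{proof}

\section{Scaling limits and exponential profiles}\label{limits}

\subsection{The limiting equation}
Given $h_n$, $t_n$ and $\eps_n\to0$, let
\[
G^n_r(p)=\eps_n^{-1}G^{h_n}_{t_n+r/\eps_n}(\eps_np).
\]
We use two regimes. In the first, $t_n=0$, $r>0$ and $\mathsf k(r)=\kappa/r$. In the second, $t_n\eps_n\to\infty$, $r\in\mathbb R$ and $\mathsf k=0$. We keep the letters $g,G$ for limits.

A \emph{solution} on $[r_1,r_2]$ is a family of measures $g_r$ on $[0,\infty)$, with $G_r(p_0)$ bounded for some $p_0$, such that for $p\ge p_0$,
\begin{equation}\label{eq}
G_{r'}(p)-G_r(p)=\int_r^{r'}\big((p+\mathsf k(u))G_u(p)+G_u(p)^2\big)du-\mathcal V(r')+\mathcal V(r).
\end{equation}
Here $\mathcal V$ is non-decreasing and does not depend on $p$. The densities $a(r)e^{-b(r)x}$, for which $G=a/(p+b)$, form a solution with $\mathcal V'=a$ when $a>0$ and
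\begin{equation}\label{ode}
a'=(\mathsf k-b)a,\qquad b'=-a .
\end{equation}

\begin{lemma}\label{comp}
(i) Suppose that $G^n_r(p_0)$ is bounded, uniformly in $n$ and $r\in[r_1,r_2]$. Then along a subsequence, $G_r^n(p)$ converges to a solution for all such $r$ and all $p>p_0$.

(ii) A solution has no atom at $0$ for almost every $r$. Its restrictions to $(0,\infty)$ are determined by $g_{r_1}$.

(iii) Let $(a,b)$ solve \eqref{ode} on $[r_1,r_2]$ with $a>0$, and let $p_0>-b(r_2)$. Suppose that $G^n_r(p)\to a(r)/(p+b(r))$ at $r=r_1$, for all $p>p_0$. Then this holds locally uniformly in $r\in(r_1,r_2)$ and $p>p_0$.
\end{lemma}

\begin{proof}
(i) By \eqref{monop}, $G^n_r(p)$ is bounded for each $p\ge p_0$. By Proposition~\ref{ricc}, $G^n_{r'}(p)\le G^n_r(p)+C(r'-r)+o(1)$ for $r<r'$. Helly's selection argument and \eqref{neg} give limiting measures on $[0,\infty)$. Proposition~\ref{ricc} then gives \eqref{eq}.

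(ii) As $p\to\infty$, \eqref{eq} shows that $p\int G_u(p)du$ is bounded. So $\int g_u(\{0\})du=0$. Next, view \eqref{eq} as a linear equation for $G+\mathcal V$ with source $\mathsf kG+G^2-p\mathcal V$, and invert the Laplace transform. The terms containing $\mathcal V$ are supported in $(-\infty,0]$. With $S_y$ the shift by $y$ to the left, we get on $(0,\infty)$
\[
g_r=S_{r-r_1}g_{r_1}+\int_{r_1}^rS_{r-u}\big(\mathsf k(u)g_u+g_u*g_u\big)du .
\]
Uniqueness follows from Gronwall's lemma, in total variation with weight $e^{-p_0x}$.

(iii) By \eqref{local}, part (i) applies on $[r_1,r_1+c]$, with $p_0$ replaced by any slightly larger number. Here $c$ depends only on $p_0$ and on bounds for $1/r$ and $a/(p_0+b)$. By (ii), any limit equals $a/(p+b)$ for almost every $r$. This function is continuous, so the inequality in the proof of (i) gives locally uniform convergence on $(r_1,r_1+c)$. Restart from $r_1+c/2$, and repeat finitely many times.
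\end{proof}

\subsection{Reduction to two variables}\label{linsec}
Fix a large time $t_0$. Let $m_0(t)=G_t(0)$, let $m_k(t)=\int x_+^k\,g_t(dx)$ for $k\ge1$, and put $\mu(t)=\int_{t_0}^tm_1$.

\begin{proposition}\label{reduce}
Fix $p_*\in(0,1]$ and $B\ge1$. Suppose that $G_r(-p_*/r)\le B/r$ for $t_0\le r\le t$. Then for each $k\ge1$,
\begin{equation}\label{mom}
m_{k+1}(t)=(k+1)!\,m_1(t)\,\mu(t)^k+O(t^{k-c}).
\end{equation}
If also $\mu(t/2)\ge t/B$, then for $t/2\le r\le r'\le t$,
\begin{equation}\label{muode}
m_1(r')-m_1(r)=\int_r^{r'}m_1(u)\Big(\frac\kappa u+\frac{2m_1(u)-1}{\mu(u)}\Big)du+O(t^{-c}).
\end{equation}
\end{proposition}

\begin{proof}
Rescale as above with $\eps_n=1/t$ and $t_n=0$, so that the final time is $1$. Let $\Lambda$ be a small power of $t$, to be chosen, and put $r_0=1/\Lambda$. Move the mass on $(-\infty,0)$ to $0$. By \eqref{neg}, the effect of this is absorbed in the errors below. The norm $\|g\|_*=\int e^{p_*x}|g|(dx)$ is submultiplicative for convolution, and $\|g_r\|_*\le C/r$ on $[r_0,1]$.

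\textbf{Step 1: a linear system.} Let $A_r(p)=(m_0(r)-G_r(p))/p$. This is the Laplace transform of the non-negative function $x\mapsto g_r((x,\infty))$ on $(0,\infty)$. Let $p$ lie on the line $\operatorname{Re}p=-p_*$ or on the circle $|p|=p_*/2$. Apply Proposition~\ref{ricc} to the pair $(p/t,0)$, with $\eps=C(\Lambda+|p|)/t$. It shows that
\begin{equation}\label{Aeq}
\partial_rA=(\kappa/r+m_0+G)A-G
\end{equation}
holds in integrated form on $[r_0,1]$, with error $C(\Lambda+|p|)^3t^{-c}$. (If $\eps>\eps_0$ this bound is trivial.) Define
\[
E_r=\exp\Big(-\int_{r_0}^rG_u\,du\Big),\qquad P_r=E_rA_r,\qquad Q_r=1-E_r+P_r .
\]
These are Laplace transforms of signed measures of norm at most $\Lambda^C$, for which we use the same letters. Since $GE=m_0E-pP$, equation \eqref{Aeq} becomes
\begin{equation}\label{PQ}
\partial_rP=(p+\kappa/r)P+m_0(Q-1),\qquad\partial_rQ=(m_0+\kappa/r)P .
\end{equation}
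In terms of measures, this reads
\begin{equation}\label{duh}
\begin{split}
P_r&=S_{r-r_0}A_{r_0}+\int_{r_0}^rS_{r-u}\Big(\frac\kappa uP_u+m_0(u)(Q_u-\delta_0)\Big)du+\text{error},\\
Q_r&=A_{r_0}+\int_{r_0}^r\Big(m_0(u)+\frac\kappa u\Big)P_u\,du+\text{error}.
\end{split}
\end{equation}
Each error is a measure of norm at most $\Lambda^C$. Its transform on the line $\operatorname{Re}p=-p_*$ is at most $(\Lambda+|p|)^Ct^{-c}$.

\textbf{Step 2: positivity.} Call $f$ \emph{admissible} if it is locally Lipschitz, vanishes on $(-\infty,0]$, and satisfies $|f|+|f'|\le e^{p_*x/2}$. Then $fe^{-p_*x}$ is Lipschitz and integrable. Mollify it at scale $1/\Omega$, with a kernel whose Fourier transform has compact support. We find that $f$ integrates each error to at most
\[
\Lambda^C/\Omega+\Omega(\Lambda+\Omega)^Ct^{-c}.
\]
With $\Omega$ a small power of $t$, this is at most $\Lambda^Ct^{-c'}$, where $c'>0$ does not depend on $\Lambda$.

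Let $(\tilde P,\tilde Q)$ solve \eqref{duh} without the errors and without the term $\delta_0$. Since $\kappa\ge0$, Picard iteration shows that these measures are \emph{non-negative}. If $f$ is admissible and $y\ge0$, then $f(\cdot-y)$ is admissible and vanishes at $0$. So by Gronwall's lemma, admissible functions integrate $P_r-\tilde P_r$ and $Q_r-\tilde Q_r$ to at most $\Lambda^Ct^{-c'}$.

A shift to the left decreases the integral of $x_+^k$ against a non-negative measure. So Gronwall's lemma also gives
\begin{equation}\label{high}
e^{\int_{r_0}^rm_0}\int x_+^k\,d(\tilde P_r+\tilde Q_r)\le2\Lambda^{C_0}\,m_{k+1}(r_0)\le C_k\Lambda^{C_0-k},
\end{equation}
where $C_0$ does not depend on $k$.

\textbf{Step 3: moments.} For $k\ge1$, put
\[
y_k=e^{\int_{r_0}^rm_0}\int x^k\,dP_r,\qquad z_k=e^{\int_{r_0}^rm_0}\int x^k\,dQ_r .
\]
Choose $\Lambda$ a small enough power of $t$ that replacing $(P,Q)$ by $(\tilde P,\tilde Q)$ on $(0,\infty)$ changes these by $O(1/\Lambda)$. Let $\Pi_r(p)=\exp\int_{r_0}^r(m_0-G(p))$. Then $y_k$ and $z_k$ are the values of $(-\partial_p)^k$ at $0$ for the functions $\Pi A$ and $\Pi A-\Pi$. By hypothesis $A$ is bounded on $|p|\le p_*/2$, uniformly in $r$, and hence so is $\Pi$. So $y_1$ and $z_1$ are bounded.

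For $2\le j<k$ and $x\ge0$ we have $x^j\le\Lambda^{-(j-1)/2}x+\Lambda^{(k-j)/2}x^k$. Integrate this against $\tilde P$ and $\tilde Q$, and use \eqref{high} with $k$ large. We get
\[
y_j,\ z_j=O(\Lambda^{-1/2})\qquad(j\ge2).
\]

Now restrict to $r\in[\frac12,1]$. By Cauchy's formula, \eqref{Aeq} and \eqref{PQ} give the following equations, in integrated form and up to $O(1/\Lambda)$:
\begin{align*}
m_1'&=(\kappa/r)\,m_1+m_0(2m_1-1),\\
y_1'&=-m_1+(m_0+\kappa/r)\,y_1+m_0z_1,\\
y_2'&=-2y_1+(m_0+\kappa/r)\,y_2+m_0z_2 .
\end{align*}
By the first two, $m_1$ and $y_1$ are Lipschitz up to $O(1/\Lambda)$. By the third, $y_1$ has integral $O(\Lambda^{-1/2})$ over every interval. Hence $y_1=O(\Lambda^{-1/4})$. Moreover $z_1-y_1=\partial_p\Pi(0)=\mu+O(1/\Lambda)$.

Thus, up to $O(\Lambda^{-1/4})$ in each Taylor coefficient, $\Pi A=m_1$ and $\Pi=1+p\mu$. Since $A=\sum_{k\ge0}(-p)^km_{k+1}/(k+1)!$, this proves \eqref{mom}.

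The second equation now shows that $m_0\mu-m_1$ has integral $O(\Lambda^{-1/4})$ over every interval. Suppose that $\mu(\frac12)\ge1/B$. Then $(2m_1-1)/\mu$ oscillates by $O(\Lambda^{-1/8})$ on intervals of length $\Lambda^{-1/8}$. So we may replace $m_0$ by $m_1/\mu$ in the first equation, at a cost $O(\Lambda^{-1/8})$. This proves \eqref{muode}.
\end{proof}

\subsection{The planar system}
Take $\mathsf k=\kappa/r$ in \eqref{ode}. Write $a=(2+\kappa)e^{w}/r^2$, and let a dot denote the derivative in $\log r$. Then \eqref{ode} reads
\[
rb=2+\kappa-\dot w,\qquad\ddot w=\dot w+(2+\kappa)(e^w-1).
\]
The only equilibrium is $w=\dot w=0$. It is a saddle, with exponents $\lambda$ and $1-\lambda$.

The quantity $\frac12\dot w^2-(2+\kappa)(e^w-w)$ has derivative $\dot w^2$. So an orbit that stays bounded as $r\to0$ lies on the unstable manifold. It is then $w\equiv0$ or, up to a dilation of $r$, one of two branches $w_\pm$. Along $w_-$, both $w$ and $\dot w$ are negative and decrease to $-\infty$. Along $w_+$, both are positive and increasing, and they explode in finite time, since $\ddot w\ge e^w-1$.

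\begin{corollary}\label{class}
Let $t_n=0$ and $\bar r\in(0,\infty]$. Suppose that for each $r<\bar r$ and all large $n$,
\[
G^{h_n}_t(-p_*/t)\le B/t,\qquad G_t^{h_n}(0)\ge1/(Bt)\qquad(t_0\le t\le r/\eps_n).
\]
Then along a subsequence $G^n_r(p)\to a(r)/(p+b(r))$, where $(w,\dot w)$ is bounded on $(0,\bar r)$. The convergence is locally uniform in $p>-b(r)$ and in $r$, up to the explosion time of $(a,b)$. If $\bar r=\infty$, then $w\equiv0$.
\end{corollary}

\begin{proof}
Lemma~\ref{comp}(i) and a diagonal argument give a limit on $(0,\bar r)$. By \eqref{mom}, it satisfies $G_r(0)-G_r(p)=p\mu'/(1+p\mu)$, with $\mu=\int_0^rm_1$. The function $\mu'=m_1$ is continuous, by \eqref{eq}. The mass of $g_r$ is positive, and for almost every $r$ it is not carried by $0$. So $\mu>0$.

Letting $p\to\infty$, we find $G=a/(p+b)$ for almost every $r$, with $b=1/\mu$ and $a=\mu'/\mu^2$. Since $\mathcal V$ is monotone, this holds for all $r$. Equation \eqref{muode} gives \eqref{ode}.

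The hypotheses give $a/b\asymp1/r$ and $b\ge p_*/r$. Since $(\log(a/b))'=\kappa/r-b+a/b$ and $b$ decreases, we also get $b\le C/r$. So $(w,\dot w)$ is bounded. The range of convergence is extended by Lemma~\ref{comp}(iii), started from a small $r_1$.
\end{proof}

\section{Leaving the saddle: proof of Theorem \ref{main}}\label{end}

\subsection{The critical point: proof of the second part of Theorem \ref{crit}}

\begin{lemma}\label{apriori}
At $h=h_c$ there are $p_*\in(0,1]$ and $B$ such that $G_t(-p_*/t)\le B/t$ and $G_t(0)\ge1/(Bt)$ for all large $t$.
\end{lemma}

\begin{proof}
\textbf{Step 1: $G_t(0)=O(1/t)$.} Let $\bar G(t)=\sup_{t'\ge t}G_{t'}(0)$, which tends to $0$ by Proposition~\ref{dilute}. If for some $n$ we have $\bar G(t+n/\bar G(t))<\bar G(t)/2$ for all large $t$, the claim follows by iteration.

Otherwise there are $\eps_n\to0$ and $t_n\ge n/\eps_n$ such that $G^n_r(0)\le1$ for $r\ge-n$, and $G^n_0(0)\ge\frac13$. Lemma~\ref{comp} gives a solution on $\mathbb R$, with $\mathsf k=0$ and $m_0\le1$. By Corollary~\ref{tail}(i) no mass escapes to infinity, so $m_0(0)\ge\frac13$. We show that this is impossible.

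For $p>0$, put
\[
H=\frac12-\int xe^{-px}g_r(dx),\qquad D=\frac12-\int x(1+px)e^{-px}g_r(dx).
\]
Differentiating \eqref{eq} in $p$ gives
\[
\partial_rH=(2G+p)H-\frac p2,\qquad\partial_rD=(2G+p)D-2pH^2 .
\]
If $H$ were ever negative, it would tend to $-\infty$. But it is bounded. So $H\ge0$ for all $p$, and $m_1\le\frac12$.

Complete $x\,g_r(dx)$ by an atom at $+\infty$ to a measure $\varpi$ of mass $\frac12$. Let $\psi(y)=1-(1+y)e^{-y}$, which is increasing. Then $H=\int(1-e^{-px})d\varpi$ and $D=\int\psi(px)d\varpi\le\frac12$. Since $(1-e^{-y})^2\le2\psi(y)$, Cauchy--Schwarz gives $H^2\le D$. Also $G\ge m_0-p/2$. Therefore
\[
\partial_rD\ge2(m_0-p)D .
\]
If $m_0\le y$, then $\varpi([0,1/(4y)])\le\frac14$, and so $D\ge\frac14\psi(p/(4y))$.

Let $r_1=\sup\{r\le0:m_0(r)\le2p\}$. On $(r_1,0]$ we have $\partial_r\log D\ge m_0\ge2p$, while $D\ge\frac14\psi(p/4)$ at all times. So $r_1$ is finite. By \eqref{eq}, $m_0(r')\le m_0(r)\exp\int_r^{r'}m_0$ for $r\le r'$, and so $m_0(r_1)\le2p$. Then $D(r_1)\ge\frac14\psi(\frac18)$, and $\int_{r_1}^0m_0\le C$ with $C$ independent of $p$. Hence $m_0(0)\le2pe^C$, which is false for small $p$.

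\textbf{Step 2: exponential moments.} Let $G_t(0)\le B/t$ for large $t$, with $B\ge1$. By \eqref{local}, there are $\varrho>1$ and $B'$ with the following property. If $0<p\le1/t$ and $G_t(-p)\le2B/t$, then $G_r(-p)\le B'/r$ on $[t,\varrho t]$.

Take $r=\varrho t$, and split the integral at $x=D_1r$ and $x=D_2/p$. By Corollary~\ref{tail}(i),
\[
r\,G_r(-p/\varrho)\le Be^{D_1pt}+e^{D_2}\Big(\frac{K_1}{D_1}+\eta B\Big)+B'e^{-D_2(1-1/\varrho)}.
\]
Choose $D_2$ large, and then $\eta$ small and $D_1$ large. The right side is then at most $2B$ whenever $pt$ is below a fixed constant. So the bound $G_t(-p)\le2B/t$ passes from $(t,p)$ to $(\varrho t,p/\varrho)$, and the product $pt$ is unchanged. At one fixed large time the bound holds for small $p$, by continuity. Induction and \eqref{monop} give $G_t(-p_*/t)\le C/t$.

\textbf{Step 3: the lower bound.} We first show that
\begin{equation}\label{low}
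G_t(-p)\ge p/2\qquad\text{whenever }(4\kappa+1)/t\le p\le\eps_0 .
\end{equation}
If not, $G^h_t(-p)\le p/2$ for some $h>h_c$. By \eqref{up} with $\eps=p$, this bound persists at the times $t+n\Delta_0$. Then $\F(h)=0$ by \eqref{Fup}, a contradiction.

Suppose now that $tG_t(0)\to0$ along a sequence, and let $p=p_*/(2t)$. By Step 2 and Cauchy--Schwarz, $G_t(-p)=o(1/t)$. Iterating \eqref{up} with $\eps=1/t$ gives $G_{Ct}(-p)=o(1/t)$ for each fixed $C>1$. For large $C$ this contradicts \eqref{low}.
\end{proof}

Corollary~\ref{class} with $\bar r=\infty$ now gives
\begin{equation}\label{fixed}
\lim_{t\to\infty}t\,G_t^{h_c}(p/t)=\frac{2+\kappa}{2+\kappa+p}\qquad(p>-2-\kappa).
\end{equation}
The case $p=0$ is Theorem~\ref{crit}(ii).

\subsection{The critical window}
By \eqref{fixed} we can fix $t_0$ such that $tG^{h_c}_t(-1/t)\le\frac52$ and $tG^{h_c}_t(0)\ge\frac12$ for $t\ge t_0$. Define
\[
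T_h=\inf\{t\ge t_0:\ tG_t^h(-1/t)>3\}.
\]
For $h\le h_c$, $T_h$ is infinite by monotonicity. For $h>h_c$ it is finite by \eqref{Fup}. By continuity, $T_h\to\infty$ as $h\downarrow h_c$.

For an exponential solution,
\[
rG_r(-1/r)=\frac{(2+\kappa)e^w}{1+\kappa-\dot w}.
\]
Along $w_+$ this increases strictly, from a value at most $2$ to infinity. Normalize $w_+$ so that it equals $3$ at $r=1$, and let $r_*>1$ be the explosion time.

\begin{proposition}\label{window}
As $h\downarrow h_c$, the function $T_hG^h_{rT_h}(p/T_h)$ converges to $a(r)/(p+b(r))$, where $(a,b)$ is given by $w_+$. The convergence is locally uniform in $0<r<r_*$ and $p>-b(r)$. Moreover,
\[
-\log\F(h)\sim r_*T_h .
\]
\end{proposition}

\begin{proof}
Apply Corollary~\ref{class} with $\eps_n=1/T_{h_n}$ and $\bar r=1$. By monotonicity and \eqref{fixed}, any limit has $m_0\ge1/r$, which excludes $w_-$. It also has $rG_r(-1/r)\le3$ for $r<1$. So it extends beyond $r=1$ with $b(1)>1$, and the convergence is uniform near $(r,p)=(1,-1)$. The definition of $T_h$ then forces $G_1(-1)=3$. This identifies the limit.

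For $r<r_*$, \eqref{Fup} at time $rT_h$ gives $\F(h)\le Ce^{-rT_h}$. For the converse, fix $l>0$. As $r\uparrow r_*$ we have $a\to\infty$ and $b\to-\infty$. So for some $r<r_*$ the limit satisfies $g_r((l,2l))>2K_1/l$. Fix $p>|b(r)|$, and then $\eta$ small. For $h$ near $h_c$, the conclusion of Corollary~\ref{tail}(ii) fails at time $rT_h$, with $\ell=lT_h$ and parameter $p/T_h$. Hence $\F(h)\ge e^{-(r_*+13l)T_h}$.
\end{proof}

\subsection{Convexity in the pinning parameter}
It remains to prove that $(h-h_c)T_h^\lambda$ has a positive finite limit.

\textbf{Step 1: the unstable coordinate.} In the variables $x_1=\mu/t$ and $x_2=m_1$, and in logarithmic time, \eqref{muode} is an approximate form of
\[
\dot x_1=x_2-x_1,\qquad\dot x_2=x_2\Big(\kappa+\frac{2x_2-1}{x_1}\Big).
\]
The saddle is at $x_1=x_2=x_*:=1/(2+\kappa)$. The Jacobian there is $\left(\begin{smallmatrix}-1&1\\\kappa&2\end{smallmatrix}\right)$, with left eigenvector $(\lambda-2,1)$ for the eigenvalue $\lambda$. At time $t=2^k$, define
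\[
\delta_k(h)=(\lambda-2)(x_1-x_*)+(x_2-x_*),
\]
and let $e_k(h)$ be the corresponding stable coordinate.

The variable $X_L$ is convex and increasing in $h$, and $x\mapsto x_+e^x$ is convex and non-decreasing. Since $\lambda\ge2$, it follows that \emph{$\delta_k$ is convex and non-decreasing in $h$}.

If $(\delta_k,e_k)$ is small and $2^{k+1}<T_h$, then Proposition~\ref{reduce} and Gronwall's lemma give
\begin{equation}\label{map}
(\delta_{k+1},e_{k+1})=(2^\lambda\delta_k,\,2^{1-\lambda}e_k)+O(\delta_k^2+e_k^2+2^{-ck}).
\end{equation}
Let $\delta^+(r)$ be the value of $\delta$ along $w_+$. It is positive on $(0,1]$, since $x_1=1/(rb)$ and $x_2=a/b^2$ exceed $x_*$. As for any unstable orbit of a smooth saddle, $\delta^+(r)\sim c_+r^\lambda$ as $r\to0$, with $c_+>0$.

Fix a small $\eta<\frac12\min_{[1/2,1]}\delta^+$. By \eqref{fixed}, we can take $k_0$ so large that $|\delta_k|+|e_k|\le\eta/2$ at $h_c$ for all $k\ge k_0$. Decrease $u_0$ so that $|\delta_{k_0}|+|e_{k_0}|\le\eta$ and $T_h>2^{k_0}$ throughout the range of $h$. By Proposition~\ref{window}, we can also ensure that $\delta_k>\eta$ whenever $2^k\in[T_h/2,T_h]$. Let
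\[
n(h)=\inf\{k\ge k_0:|\delta_k(h)|>\eta\}.
\]
By induction, for $k_0\le k<n(h)$ we have $2^{k+1}<T_h$ and $|e_k|\le2\eta$, so \eqref{map} applies. It gives
\[
|e_{k+1}|-|\delta_{k+1}|\le\tfrac34\big(|e_k|-|\delta_k|\big)+C2^{-ck}.
\]
Hence there is $c'>0$ such that, with $\eta_k=2^{-c'k}$, we have $|e_k|\le|\delta_k|+C\eta_k$ and
\begin{equation}\label{rec}
\delta_{k+1}=2^\lambda\delta_k+O(\delta_k^2+\eta_k^2)\qquad(k_0\le k<n(h)).
\end{equation}

If $n(h)=\infty$, reading \eqref{rec} backwards gives $\delta_k=O(\eta_k^2)$. This is the case at $h_c$. So the convex functions
\[
f_k(u)=\delta_k(h_c+u)-\delta_k(h_c)
\]
also satisfy \eqref{rec}. For $h>h_c$, $n(h)$ is finite because $T_h$ is. For $h=h_c-u$ with $u>0$, we have $W_L^h\le e^{-u}W_L^{h_c}$. So $m_1^h\le e^{-\theta u}m_1^{h_c}$ and $\limsup\delta_k<0$, and again $n(h)$ is finite.

\textbf{Step 2: the slope converges.} For large $k$, the set $\{h:n(h)>k\}$ is a closed interval around $h_c$, contained in $(h_c-u_0,h_c+u_0)$. At each of its ends, $|\delta_j|=\eta$ for some $j\le k$, and \eqref{map} forces $j=k$. So it contains points $h_c\pm u_k^\pm$ with
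\[
f_k(\pm u_k^\pm)=\pm\eta_k .
\]
By \eqref{rec}, $f_{k+1}(\pm u_k^\pm)=\pm2^\lambda\eta_k(1+O(\eta_k))$. In particular $u^\pm_{k+1}<u^\pm_k$.

Put $s_k^\pm=2^{-\lambda k}\eta_k/u_k^\pm$. By convexity, $f_k(u)/u$ and $f_{k+1}(u)/u$ are non-decreasing in $u$. Hence
\[
s_k^-\le s_k^+,\qquad s_{k+1}^+\le(1+C\eta_k)s_k^+,\qquad s_{k+1}^-\ge(1-C\eta_k)s_k^- .
\]
Since $\sum\eta_k<\infty$, the second inequality shows that $s_k^+$ has a finite limit $s_\infty$. The other two show that $s_\infty>0$.

\textbf{Step 3: matching.} Let $h=h_c+u$ with $u\downarrow0$, and define $k$ by $u^+_{k+1}<u\le u_k^+$. By convexity and Step 2,
\[
f_{k+1}(u)=(s_\infty+o(1))\,2^{\lambda(k+1)}u,\qquad f_{k+1}(u)\ge\eta_{k+1}.
\]
For $k<i<n(h)$, the relative error in \eqref{rec} is $O(f_i+\eta_i)$, and $f_i$ at least triples at each step. So
\begin{equation}\label{match}
f_j(u)=s_\infty u\,2^{\lambda j}\big(1+O(f_j(u))+o(1)\big)\qquad(k<j\le n(h)).
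\end{equation}

By continuity $n(h)\to\infty$. The ratio $2^{n(h)}/T_h$ stays bounded away from $0$. Otherwise Corollary~\ref{class}, with $\eps_n=2^{-n(h_n)}$ and $\bar r=\infty$, would give $\delta_{n(h_n)}\to0$.

Fix a small $r>0$, and choose $j$ with $2^j/T_h\in[r,2r]$. Then $j\le n(h)$. By Proposition~\ref{window},
\[
f_j(u)=\delta^+(2^j/T_h)+o(1).
\]
This eventually exceeds $\eta_j$, so $j>k$. Compare with \eqref{match}, and let first $u$ and then $r$ tend to $0$. We obtain $s_\infty uT_h^\lambda\to c_+$. With Proposition~\ref{window}, this proves Theorem~\ref{main}, with
\[
K=r_*\,(c_+/s_\infty)^{1/\lambda}.
\]
\qed

\appendix
\section{Proof of Proposition \ref{models}}\label{app}

In each case, $U_\eta^+$ and $U_\eta^-$ are the maximum and the minimum of $U$ over the extensions of $J$ allowed in (H3).

\subsection{The defect line}
Take $U(J)=\mathbf P(\tau_1=|J|)$, $\bar U(J)=C\Phi(|J|)$ and $\|J\|=|J|$. The hypotheses follow at once from \eqref{line}, with $c_*=c_\tau^\theta$.

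\subsection{The random walk}
Let $\xi_n=S'_n-S'_{n-1}$ and $\xi(J)=\sum_{n\in J}\xi_n$. Write $e^\beta=1+e^h$ and expand the weight. The partition function with free endpoint becomes $\sum_{n\le N}Z_{0,n}$, with $U(J)=\mathbf P(S_{|J|}=\xi(J))$. Take $\bar U(J)=C\Phi(|J|)$ and $\|J\|=|J|+|\xi(J)|^2$. Then (H1) and (H2) hold.

By the local limit theorem, for $|J|=n$,
\[
n^{d/2}U_\eta^\pm(J)=2\Big(\frac d{2\pi}\Big)^{d/2}e^{-d|\xi(J)|^2/(2n)}+O(\sqrt\eta+1/n).
\]
Raise this to the power $2/d$ and use the central limit theorem, whose error for smooth test functions is $O(n^{-1/2})$. This gives the first part of (H3), with $c_*=2^{2/d}\frac d{2\pi}(1+\frac2d)^{-d/2}$. The second part follows from the standard bound $\mathbf P(S_n=x)\ge cn^{-d/2}e^{-C|x|^2/n}$, valid whenever the left side is positive.

\subsection{The quenched renewal}
Let $\xi_n=\sigma_n-\sigma_{n-1}$ and $u_\tau(n)=\mathbf P(n\in\tau)$. The same expansion, used in \cite{AB}, shows that the partition function is $(1+e^{-h})Z_{0,N}$, with $U(J)=u_\tau(\xi(J))>0$. We may assume that $\gamma<1-\alpha$. We first show that
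\begin{equation}\label{doney}
u_\tau(n)=c\,n^{\alpha-1}\big(1+O(n^{-\gamma})\big).
\end{equation}
By \eqref{ren}, $1-\mathbf Ez^{\tau_1}=c_1(1-z)^\alpha+\sum_nd_nz^n$, with $d_n=O(n^{-1-\alpha-\gamma})$ and $\sum d_n=0$. The coefficients $w_n$ of $(1-z)^{-\alpha}$ satisfy $w_n=n^{\alpha-1}(1+O(1/n))/\Gamma(\alpha)$. Splitting the convolution at $n/2$ and using $\sum d_n=0$ gives $(d*w)_n=O(n^{-1-\gamma})$.

So $(1-\mathbf Ez^{\tau_1})(1-z)^{-\alpha}$ has coefficients $O(n^{-1-\gamma})$, and it has no zero in the closed unit disc. By Wiener's lemma for polynomial decay \cite{Ja}, the reciprocal of such a function also has coefficients $O(n^{-1-\gamma})$. Convolving them with $w$ gives \eqref{doney}.

Let $\varphi(x)=x^{\tilde\alpha}(\log(e+x))^\kappa$ and $b_n=\varphi^{-1}(n)$. Then $b_n^{\alpha-1}=c\,\Phi(n)(1+O((\log n)^{-1/2}))$. Take
\[
\bar U(J)=C(1+\xi(J))^{\alpha-1},\qquad\|J\|=|J|+\varphi(\xi(J)).
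\]
We have $\PP(\sigma_n>x)\le n\E[\sigma_1\wedge x]/x\le Cn/\varphi(x)$, which gives (H2). It also gives the second part of (H3), since $U_1^-((0,n])\ge c(\sigma_n+b_n)^{\alpha-1}$.

By \eqref{ren}, $-n\log\E e^{-y\sigma_1/b_n}$ equals $c_2y^{\tilde\alpha}(1+O((\log n)^{-c}))$ for $|\log y|\le\sqrt{\log n}$. It is at least $cy^{\tilde\alpha}$ for all $y\ge1$. So for each $s>0$,
\[
\E\Big[\Big(\frac{b_n}{\sigma_n}\Big)^s\Big]=\frac1{\Gamma(s)}\int_0^\infty y^{s-1}\big(\E e^{-y\sigma_1/b_n}\big)^ndy=c(s)+O((\log n)^{-c}),
\]
with $c(s)>0$. The case $s=1-\alpha$ gives (H1). Finally, $\|J_i\|\le\eta n$ implies $\xi(J_i)\le C\eta b_n$. Since $(1-\alpha)\theta=\tilde\alpha$, \eqref{doney} gives
\[
U_\eta^\pm((0,n])^\theta=c\,\sigma_n^{-\tilde\alpha}\big(1+O(\sigma_n^{-\gamma}+\eta\,b_n/\sigma_n)\big).
\]
Taking expectations proves the first part of (H3).\qed

\begin{thebibliography}{99}
\bibitem{AB} K. S. Alexander and Q. Berger, Pinning of a renewal on a quenched renewal, arXiv:1608.03265.
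\bibitem{AZ} K. S. Alexander and N. Zygouras, Quenched and annealed critical points in polymer pinning models, \emph{Comm. Math. Phys.} 291 (2009).
\bibitem{BL11} Q. Berger and H. Lacoin, The effect of disorder on the free-energy for the random walk pinning model: smoothing of the phase transition and low temperature asymptotics, \emph{J. Stat. Phys.} 142 (2011).
\bibitem{BL18} Q. Berger and H. Lacoin, Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift, arXiv:1503.07315.
\bibitem{BL25} Q. Berger and H. Lacoin, The random walk pinning model I and II, arXiv:2509.08789 and arXiv:2509.08769.
\bibitem{BT} Q. Berger and F. L. Toninelli, On the critical point of the random walk pinning model in dimension $d=3$, arXiv:0911.1661.
\bibitem{BGdH} M. Birkner, A. Greven and F. den Hollander, Collision local time of transient random walks and intermediate phases in interacting stochastic systems, \emph{Electron. J. Probab.} 16 (2011).
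\bibitem{BS} M. Birkner and R. Sun, Annealed vs quenched critical points for a random walk pinning model, arXiv:0807.2752; Disorder relevance for the random walk pinning model in dimension 3, arXiv:0912.1663.
\bibitem{Bu} D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973).
\bibitem{CDDHLS} X. Chen, V. Dagard, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, The Derrida--Retaux conjecture on recursive models, \emph{Ann. Probab.} 49 (2021).
\bibitem{CDDS} X. Chen, V. Dagard, B. Derrida and Z. Shi, The critical behaviors and the scaling functions of a coalescence equation, \emph{J. Phys. A} 53 (2020).
\bibitem{CDHLS} X. Chen, B. Derrida, Y. Hu, M. Lifshits and Z. Shi, A max-type recursive model: some properties and open questions, in \emph{Sojourns in Probability Theory and Statistical Physics III}, Springer, 2019.
\bibitem{DGLT} B. Derrida, G. Giacomin, H. Lacoin and F. L. Toninelli, Fractional moment bounds and disorder relevance for pinning models, \emph{Comm. Math. Phys.} 287 (2009).
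\bibitem{DR} B. Derrida and M. Retaux, The depinning transition in presence of disorder: a toy model, \emph{J. Stat. Phys.} 156 (2014).
\bibitem{GT} G. Giacomin and F. L. Toninelli, Smoothing effect of quenched disorder on polymer depinning transitions, \emph{Comm. Math. Phys.} 266 (2006).
\bibitem{HMP} Y. Hu, B. Mallein and M. Pain, An exactly solvable continuous-time Derrida--Retaux model, arXiv:1811.08749.
\bibitem{Ja} S. Jaffard, Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).
\bibitem{JL} S. Junk and H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562.
\bibitem{La} H. Lacoin, The localization transition for the directed polymer in a random environment is smooth, preprint, 2025.
\bibitem{MN} E. McCulloch and A. Nahum, Bayesian tracking of a diffusing target in two and three dimensions, arXiv:2609.00144.
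\bibitem{Si} B. Simon, A new approach to inverse spectral theory, I. Fundamental formalism, \emph{Ann. of Math.} 150 (1999).
\bibitem{TC} L.-H. Tang and H. Chat\'e, Rare-event induced binding transition of heteropolymers, \emph{Phys. Rev. Lett.} 86 (2001).
\end{thebibliography}

\end{document}
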